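\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\conv}{\mathrm{conv}}

\title{The Johnson-Lindenstrauss lemma almost characterizes\\ Hilbert space, even without linearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that every $n$-point subset of a normed space $X$ embeds with distortion $O(1)$, by a mapping that need not be linear, into some normed space of dimension $O(\log n)$. We prove that $X$ is almost Euclidean: its $N$-dimensional subspaces are at distance at most $\exp(O(\sqrt{\log N\log\log N}))$ from Hilbert space. In particular, $X$ has type $2-\e$ and cotype $2+\e$ for every $\e>0$. Johnson and Naor obtained a bound in terms of $\log^*N$ when the mappings are linear and take values in $X$. We show that no such bound holds here. Under our hypothesis the distance can exceed any prescribed power of $\log N$, and it can be as large as $\log\log\log N$ even if the targets are subspaces of $X$. Thus the nonlinear version of the lemma holds in strictly more spaces than the linear one.
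\end{abstract}

\section{Introduction}

By the Johnson-Lindenstrauss (J-L) lemma~\cite{JL84}, for any points $x_1,\ldots,x_n$ in a Hilbert space there are points $y_1,\ldots,y_n$ in a Euclidean space of dimension $O(\log n)$ such that
\begin{equation}\label{eq:JL}
\|x_i-x_j\|\le\|y_i-y_j\|\le D\|x_i-x_j\|\qquad(1\le i,j\le n),
\end{equation}
where $D$ is a universal constant. The question of which other Banach spaces allow such a reduction of dimension was raised already in~\cite[Problem 3]{JL84}; see~\cite{Naor18} for a survey.

Johnson and Naor~\cite{JN10}, building on~\cite{CS02,LMN05}, studied this question when $x_i\mapsto y_i$ is required to be the restriction of a linear operator from the space $X$ to a subspace of $X$ of dimension $O(\log n)$. They showed that all $N$-dimensional subspaces of $X$ are then within distance $2^{2^{O(\log^*N)}}$ of Hilbert space, and that $X$ need not be isomorphic to a Hilbert space.

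Condition~\eqref{eq:JL} involves only distances, but without linearity the known negative results concern particular spaces. Finite subsets of $\ell_\infty$ can require polynomial dimension in any norm~\cite{Mat96}. The same is true for embeddings of subsets of $\ell_1$ into $\ell_1^d$~\cite{BC05,LN04}, or into subspaces of the trace class~\cite{NPS20}. Recently Naor and Ren~\cite{NR26} proved that for $2<p<\infty$ subsets of $\ell_p$ need not embed into $\ell_p^{O(\log n)}$, and they conjectured the same for $1<p<2$. Nonlinear mappings can be far more efficient than linear ones: for $1<p<\infty$, $p\neq2$, they achieve dimension $n^{o(1)}$ in $\ell_p$~\cite{OAI26}, which linear mappings cannot do~\cite{LMN05}. The purpose of this paper is to show that logarithmic dimension nevertheless forces an arbitrary space to be almost Euclidean, whatever the mapping and whatever the target norm.

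All spaces are real. A set $\{x_1,\ldots,x_n\}\subseteq X$ embeds with distortion $D$ into a normed space $Y$ if~\eqref{eq:JL} holds for some $y_1,\ldots,y_n\in Y$. We say that $X$ satisfies the \emph{metric J-L lemma} if there are $K,D\ge1$ such that for all $n\ge2$ every $n$-point subset of $X$ embeds with distortion $D$ into a normed space of dimension at most $K\log n$. The target may depend on the subset. For a finite dimensional space $E$ let $c_2(E)$ be its Banach-Mazur distance to Hilbert space, and put
$$
\Delta_X(N)=\sup\{c_2(E):\ E\subseteq X,\ \dim E\le N\}.
$$

\begin{thm}\label{thm:upper}
There is a universal constant $C$ with the following property. Let $N\ge3$ and $K,D\ge1$. Let $X$ be a normed space such that for $2\le n\le2^{N^2}$ every $n$-point subset of $X$ embeds with distortion $D$ into some normed space of dimension at most $K\log n$. Then
\begin{equation}\label{eq:main}
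\Delta_X(N)\le\exp\left(C\sqrt{\log N\cdot\log(KD\log N)}\right).
\end{equation}
Moreover, the cotype $2$ constant of every $N$-dimensional subspace of $X$ is at most $(KD\log N)^C$.
\end{thm}

Since $K$ and $D$ may grow with $N$, the theorem rules out more than the metric J-L lemma.

\begin{cor}\label{cor:type}
There is a universal constant $c>0$ such that if $0<\e<1$ and a Banach space $X$ fails to have type $2-\e$ or fails to have cotype $2+\e$, then for infinitely many $n$ there is an $n$-point subset of $X$ that does not embed with distortion $(\log n)^{c\e^2}$ into any normed space of dimension at most $(\log n)^{1+c\e^2}$.
\end{cor}

For example, no infinite dimensional $L_p$ space with $p\ne2$ satisfies the metric J-L lemma. This contains the statement conjectured in~\cite{NR26}, with $\ell_p^d$ replaced by an arbitrary target.

As in~\cite{JN10}, we bound type and cotype separately, iterate, and apply Kwapie\'n's theorem. The difficulty is to produce a linear operator. One can smooth and differentiate an embedding of a net of an $m$-dimensional subspace, as in the work on Bourgain's discretization theorem~\cite{Bou87,GNS12}. But such a net has exponentially many points, so the target may have dimension $m$ and nothing is learned. We use instead a tree of subspaces of dimension about $k$, where $k$ is much smaller than $m$. The derivatives along the tree fit together into one operator of rank about $k$ on the whole $m$-dimensional space. It is bounded on each subspace of the tree, and on average it does not contract the root. An operator of small rank shrinks most vectors of an orthonormal basis, so we reach a contradiction if the root approximates such a basis in the norm of $X$. When cotype fails, a random subspace does this. When type fails, we use the non-rigidity of the Walsh matrix. This phenomenon was discovered by Alman and Williams~\cite{AW17}, and Malykhin~\cite{Mal22} deduced from it that the Walsh system has low dimensional approximations in $L_p$ for $p<2$. We need a version with control of norms, for which we give a short direct proof.

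\medskip

The bound~\eqref{eq:main} is much larger than the one in~\cite{JN10}. At least part of this loss is necessary.

\begin{thm}\label{thm:lower}
\begin{enumerate}
\item[(a)] There is a Banach space $Z$ that satisfies the metric J-L lemma with targets that are subspaces of $Z$, and such that $\Delta_Z(N)\ge c\log\log\log N$ for some $c>0$ and all large $N$.
\item[(b)] For every $a\ge1$ there is a Banach space $X_a$ that satisfies the metric J-L lemma, and such that $\Delta_{X_a}(N)\ge c_a(\log N/\log\log N)^{a/2}$ for some $c_a>0$ and all large $N$.
\end{enumerate}
\end{thm}

By~\cite{JN10}, the space $Z$ does not satisfy the linear J-L lemma. It is a twisted sum of Hilbert spaces in the sense of Kalton and Peck~\cite{KP79}. The space $X_a$ is a modular sequence space. For $i\in\N$ and $0<t\le1$ put
\begin{equation}\label{eq:Phi}
\beta_i=\frac1{2a\log\log(i+20)},\qquad w_i(t)=\Big(1+\beta_i\log\frac1t\Big)^a,\qquad\Phi_i(t)=t^2w_i(t),
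\end{equation}
and let $\Phi_i(0)=0$. The functions $\Phi_i$ are convex, and $X_a$ is the completion of the finitely supported sequences under the norm whose unit ball is $\{x:\ \max_i|x_i|\le1,\ \sum_i\Phi_i(|x_i|)\le1\}$. The embeddings in both examples rely on the localization theorem for electrical flows of Schild, Rao and Srivastava~\cite{SRS18}. The idea of using this theorem for dimension reduction, by truncating increments and projecting them back onto gradients, is taken from~\cite{OAI26}.

\section{Proof of Theorem~\ref{thm:upper}}\label{sec:upper}

We write $|\cdot|$ for Euclidean norms, $e_1,e_2,\ldots$ for the coordinate vectors, and $\lesssim$ for an inequality up to a universal factor. Put
$$
\Lambda=KD\log N.
$$
By John's theorem we may assume that $N$ exceeds a large universal constant and that $\Lambda\le N$.

For an operator $T$ from a Euclidean space to a normed space let $\ell(T)=(\E\|Tg\|^2)^{1/2}$, where $g$ is a standard Gaussian vector. Recall that $\|T\|\le\ell(T)\lesssim\E\|Tg\|$ and $\ell(TS)\le\ell(T)\|S\|$. The Gaussian type $2$ and cotype $2$ constants $T_2(E)$ and $C_2(E)$ are the least numbers such that
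$$
\frac1{C_2(E)}\Big(\sum_i\|Te_i\|^2\Big)^{1/2}\le\ell(T)\le T_2(E)\Big(\sum_i\|Te_i\|^2\Big)^{1/2}
$$
for all $n$ and all $T:\ell_2^n\to E$. Kwapie\'n's theorem~\cite{Kw72} says that $c_2(E)\le T_2(E)C_2(E)$.

Let $m\le2N$ be a power of $2$, let $L=2^s$ satisfy $2\le L\le m$, and put $k=m/L$. Let $\cD$ be the family of dyadic subintervals of $[m]=\{1,\ldots,m\}$ of length at least $k$. It is a binary tree of depth $s$ with root $[m]$, and its set $\cL$ of leaves has $L$ elements. Let $P_A$ be the coordinate projection onto $\R^A$. The hypothesis of Theorem~\ref{thm:upper} is used only in the following lemma.

\begin{lem}\label{lem:linear}
Let $T:\ell_2^m\to X$ be linear and put $\eta=N^{-8}\|T\|$. For each $A\in\cD$ let $E_A\subseteq\R^A$ be a subspace of dimension at most $3k$, with $E_B=\R^B$ for $B\in\cL$. Let $\chi_1,\ldots,\chi_m$ be an orthonormal basis of $\R^m$, and let $r_1,\ldots,r_m\in\R^m$ satisfy $\chi_i+r_i\in E_{[m]}$ and $\frac1m\sum_i|r_i|\le N$. Then there are a normed space $Y$ with $\dim Y\lesssim\Lambda^4k$ and a linear operator $u:\R^m\to Y$ such that
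\begin{equation}\label{eq:u upper}
\|uv\|\le D\|Tv\|+\eta|v|\qquad(A\in\cD,\ v\in E_A),
\end{equation}
\begin{equation}\label{eq:u lower}
\frac1m\sum_{i=1}^m\|T\chi_i\|\le\frac1m\sum_{i=1}^m\|u\chi_i\|+\frac{2D}m\sum_{i=1}^m\sum_{B\in\cL}\|TP_Br_i\|+\eta.
\end{equation}
\end{lem}

\begin{proof}
We may assume that $\|T\|=1$. For $A\in\cD$ define
$$
G_A=\sum_{A'\supseteq A}P_AE_{A'},\qquad
V_A=\begin{cases}\R^A&\text{if $A$ is a leaf,}\\ G_B+G_{B'}&\text{if $A$ has children $B,B'$,}\end{cases}\qquad
Z_A=\sum_{A'\supseteq A}V_{A'}.
$$
If $B$ is a child of $A$ then $P_BG_A\subseteq G_B$. Hence $E_A\subseteq G_A\subseteq V_A$ and $G_B\subseteq V_A\cap V_B$. Also, $\dim Z_A\le6k(s+1)^2$.

Put $\rho=N^{-40}$ and $\delta=\rho^{s+3}$. For each leaf $B$ take a $\delta$-net of the Euclidean ball of radius $3$ in $Z_B$, and let $\cN$ be the union of these nets. We can arrange that
$$
\log|\cN|\le\log L+6k(s+1)^2\log(9/\delta)\lesssim k(\log N)^4.
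$$
In particular $|\cN|\le2^{N^2}$. So there is an embedding $f$ of $T(\cN)$, satisfying~\eqref{eq:JL}, into a space $Y$ with $\dim Y\lesssim\Lambda^4k$ and $\dim Y\le N^3$. The mapping $f\circ T$ is $D$-Lipschitz on $\cN$ for the Euclidean metric. Extending its coordinates in an Auerbach basis of $Y$, we obtain an extension $h:\R^m\to Y$ with Lipschitz constant at most $D\dim Y\le\Gamma$, where $\Gamma=N^4$. If $A\in\cD$ and $y,y'\in Z_A$ have length at most $3$, then approximation by net points gives
\begin{equation}\label{eq:coarse}
\|T(y-y')\|-4\Gamma\delta\le\|h(y)-h(y')\|\le D\|T(y-y')\|+4\Gamma\delta.
\end{equation}

For $A$ at depth $j$ let $\xi_A$ be uniform in the ball of radius $\rho^{j+1}$ in $V_A$, these vectors being independent. Define
$$
h_A(y)=\E\,h\Big(y+\sum_{A'\supseteq A}\xi_{A'}\Big).
$$
If $\phi$ is Lipschitz and $\xi$ is uniform in the ball of radius $r$ in a subspace $V$, then the derivative of $\E\phi(y+\xi)$ in a direction $v\in V$ equals $\frac{\dim V}r\E[\langle\zeta,v\rangle\phi(y+r\zeta)]$, where $\zeta$ is uniform on the unit sphere of $V$. Therefore $h_A$ has at every $y\in\R^m$ a derivative $J_A(y):V_A\to Y$ along $V_A$, and
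\begin{equation}\label{eq:second}
\|J_A(y)\|\le\Gamma,\qquad\|J_A(y)-J_A(y')\|\le\frac{m\Gamma}{\rho^{j+1}}|y-y'|\qquad(y,y'\in\R^m).
\end{equation}

Let $y$ belong to the unit ball of $V_{[m]}$, and define
$$
u_yv=\sum_{B\in\cL}J_B(y)P_Bv\qquad(v\in\R^m).
$$
If $B$ is a child of $A$ then $h_B(y)=\E h_A(y+\xi_B)$. So for $v\in G_B$ we have $J_B(y)v=\E J_A(y+\xi_B)v$, and~\eqref{eq:second} gives $\|J_B(y)v-J_A(y)v\|\le m\Gamma\rho|v|$. Now let $v\in G_A$. Split it as $P_Bv+P_{B'}v$, where $B,B'$ are the children of $A$, and repeat down to the leaves. This yields
\begin{equation}\label{eq:consistent}
\|u_yv-J_A(y)v\|\le2Lm\Gamma\rho|v|\le N^{-30}|v|\qquad(v\in G_A).
\end{equation}
Next, let $v\in V_A$ be a unit vector and $t=\rho^{j+2}$, where $j$ is the depth of $A$. By~\eqref{eq:second} and~\eqref{eq:coarse},
$$
\|J_A(y)v\|\le\frac{\|h_A(y+tv)-h_A(y)\|}t+m\Gamma\rho\le D\|Tv\|+4\Gamma\rho+m\Gamma\rho.
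$$
Together with~\eqref{eq:consistent}, this shows that every $u_y$ satisfies~\eqref{eq:u upper}, even with $N^{-10}$ in place of $\eta$.

Finally, let $y$ be uniform in the unit ball of $V_{[m]}$, let $x\in E_{[m]}$ be a unit vector, and take $t=\sqrt\rho$. Since $\|h_{[m]}-h\|\le\Gamma\rho$ everywhere, \eqref{eq:coarse} implies that
$$
t\|Tx\|-4\Gamma\delta-2\Gamma\rho\le\int_0^t\|J_{[m]}(y+\sigma x)x\|\,d\sigma.
$$
The laws of $y+\sigma x$ and $y$ are within $m\sigma$ in total variation, and the integrand is at most $\Gamma$. Taking expectations and using~\eqref{eq:consistent}, we get $\E\|u_yx\|\ge\|Tx\|-N^{-10}$. Hence for some $y$ the operator $u=u_y$ satisfies
$$
\sum_i\|T(\chi_i+r_i)\|\le\sum_i\|u(\chi_i+r_i)\|+N^{-10}\sum_i(1+|r_i|).
$$
Since $\|Tr_i\|\le\sum_{B\in\cL}\|TP_Br_i\|$ and $\|ur_i\|\le D\sum_{B\in\cL}\|TP_Br_i\|+N^{-10}\sqrt L|r_i|$, this implies~\eqref{eq:u lower}.
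\end{proof}

The small dimension of $Y$ will be used as follows. Let $v:\ell_2^m\to Y$ be any operator, choose norming functionals $y_i^*$ for the vectors $v\chi_i$, and let $P$ be the orthogonal projection onto $v^*Y^*$. Then $\|v\chi_i\|=\langle v^*y_i^*,P\chi_i\rangle\le\|v\||P\chi_i|$, and $\sum_i|P\chi_i|^2\le\dim Y$. So
\begin{equation}\label{eq:rank}
\frac1m\sum_{i=1}^m\|v\chi_i\|\le\sqrt{\frac{\dim Y}m}\,\|v\|\lesssim\frac{\Lambda^2}{\sqrt L}\|v\|.
\end{equation}
We will estimate $\|v\|^2$ by the sum of the squared norms of the restrictions of $v$ to the members of an orthogonal decomposition.

We begin with cotype. Given an operator $T$ on a Euclidean space, choose an orthonormal basis $\chi_1,\chi_2,\ldots$ greedily, so that $\sigma_j=\|T\chi_j\|$ is the norm of $T$ on the span of $\{\chi_i\}_{i\ge j}$. The next lemma is an estimate of weak cotype $2$ in the sense of Milman and Pisier~\cite{MP86}.

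\begin{lem}\label{lem:cotype}
If $T$ is an operator into $X$ from a Euclidean space of dimension at most $2N$, then $\sigma_j\lesssim\Lambda^{10}\ell(T)/\sqrt j$ for all $j$.
\end{lem}

\begin{proof}
Let $j_0$ maximize $\sqrt j\sigma_j$, and write $\sigma=\sigma_{j_0}$ and $\ell=\ell(T)$. Let $L$ be the power of $2$ in $[C_0\Lambda^6,2C_0\Lambda^6)$, where $C_0$ is a large universal constant. If $j_0<4L$ we are done, because $\sigma\le\ell$. Otherwise let $m$ be the power of $2$ in $(j_0/4,j_0/2]$, and replace $T$ by its restriction to the span of $\{\chi_j:\ j_0-m<j\le j_0\}$. After relabeling, $T$ is defined on $\ell_2^m$ and
$$
\|T\|\le\sqrt2\,\sigma,\qquad\ell(T)\le\ell,\qquad\|T\chi_i\|\ge\sigma\quad(1\le i\le m).
$$

If $P$ is the orthogonal projection onto a uniformly random subspace of dimension $k=m/L$, then $\E\|TP\|^2\lesssim(\ell^2+k\|T\|^2)/m$. This is the standard consequence of concentration on the sphere and a union bound over a $\frac12$-net of $S^{k-1}$. So we can rotate the coordinates in such a way that
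\begin{equation}\label{eq:blocks}
\sum_{B\in\cL}\|TP_B\|^2\lesssim\sigma^2+\frac{\ell^2}k.
\end{equation}

Let $g_1,\ldots,g_k$ be independent standard Gaussian vectors in $\R^m$, let $E_{[m]}$ be their span, and put
$$
r_i=\frac1k\sum_{l=1}^k\langle g_l,\chi_i\rangle g_l-\chi_i=\Big(\frac1k\sum_{l=1}^k\langle g_l,\chi_i\rangle^2-1\Big)\chi_i+\frac1k\sum_{l=1}^k\langle g_l,\chi_i\rangle g_l^\perp.
$$
Here $g_l^\perp$ is the component of $g_l$ orthogonal to $\chi_i$, which is independent of $\langle g_l,\chi_i\rangle$. It follows that $\E\|Sr_i\|\le3\ell(S)/\sqrt k$ for every operator $S$ on $\ell_2^m$. Applying this to the operators $TP_B$ and to the identity, we can fix the $g_l$ so that
$$
\frac1m\sum_i\sum_{B\in\cL}\|TP_Br_i\|\lesssim\frac{L\ell}{\sqrt k},\qquad\frac1m\sum_i|r_i|\lesssim\sqrt L.
$$
Apply Lemma~\ref{lem:linear}, with $E_A=\{0\}$ if $A$ is neither the root nor a leaf. By~\eqref{eq:u upper} and~\eqref{eq:blocks} we have $\|u\|\lesssim\Lambda(\sigma+\ell/\sqrt k)$. So~\eqref{eq:u lower} and~\eqref{eq:rank} give
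$$
\sigma\lesssim\frac{\Lambda^3}{\sqrt L}\Big(\sigma+\frac\ell{\sqrt k}\Big)+\frac{\Lambda L\ell}{\sqrt k}+N^{-8}\sigma.
$$
If $C_0$ is large enough, the terms that contain $\sigma$ can be absorbed on the left. Thus $\sigma\lesssim\Lambda L^{3/2}\ell/\sqrt m\lesssim\Lambda^{10}\ell/\sqrt{j_0}$.
\end{proof}

Let $T:\ell_2^n\to X$ have rank at most $2N$ and let $(f_i)$ be an orthonormal basis of $\ell_2^n$. Apply Lemma~\ref{lem:cotype} on $(\ker T)^\perp$, and let $\Pi_t$ be the orthogonal projection onto the span of $\{\chi_j:\ 2^t\le j<2^{t+1}\}$. Then
\begin{equation}\label{eq:cotype}
\Big(\sum_i\|Tf_i\|^2\Big)^{1/2}\le\sum_t\sigma_{2^t}\Big(\sum_i|\Pi_tf_i|^2\Big)^{1/2}\le\sum_t2^{t/2}\sigma_{2^t}\lesssim\Lambda^{11}\ell(T).
\end{equation}
This proves the assertion about cotype in Theorem~\ref{thm:upper}.

\medskip

We turn to type. Let $\tau(j)$ be the least constant such that $\ell(T)\le\tau(j)(\sum_i\|Te_i\|^2)^{1/2}$ for all $T:\ell_2^j\to X$. Then $\tau$ is nondecreasing and $1\le\tau(j)\le\sqrt j$. We need the following known fact: if $T:\ell_2^n\to X$ and $F\subseteq\ell_2^n$ has dimension $j$, then
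\begin{equation}\label{eq:TJ}
\ell(T|_F)\le2\tau(j)\Big(\sum_{i=1}^n\|Te_i\|^2\Big)^{1/2}.
\end{equation}
It is dual to the theorem of Tomczak-Jaegermann~\cite{TJ79} that the $2$-summing norm $\pi_2$ of an operator of rank $j$ is computed on $j$ vectors up to a factor of $2$. Indeed, by the Hahn-Banach theorem there is $w:F\to X^*$ such that $\mathrm{tr}(w^*S)\le\ell(S)$ for all $S:F\to X$, with equality for $S=T|_F$. By the definition of $\tau(j)$ we have $\sum_l\|wf_l\|^2\le\tau(j)^2$ for every orthonormal basis $(f_l)$ of $F$. Every contraction of $F$ is an average of orthogonal operators, so the quoted theorem gives $\pi_2(w)\le2\tau(j)$. If $P$ is the orthogonal projection onto $F$, then $\ell(T|_F)=\sum_i\langle wPe_i,Te_i\rangle$ and $\sum_i\|wPe_i\|^2\le\pi_2(w)^2$, which proves~\eqref{eq:TJ}. Taking $F=(\ker T)^\perp$, we see in particular that $T_2(E)\le2\tau(N)$ whenever $E\subseteq X$ and $\dim E\le N$.

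Here is the form of non-rigidity that we use. Its point is the bound on $\|R\|$.

\begin{lem}\label{lem:walsh}
Let $m$ and $L=2^s$ be powers of $2$ with $2\le L\le m^{1/20}$. There are an orthogonal $m\times m$ matrix $W$ with entries $\pm m^{-1/2}$, and a matrix $R$ with at most $L^2m^{3/4}$ nonzero entries in each row, such that $\|R\|\le L$ and $W+R$ has rank at most $m/L$.
\end{lem}

\begin{proof}
Write $m/L=2^t$. A Hamming ball of radius $t/4$ occupies at most an $e^{-t/8}$ fraction of $\mathbb{F}_2^t$, and $L\le e^{t/8}$. So there are $c_1,\ldots,c_L\in\mathbb{F}_2^t$ at mutual distance at least $t/4$. Let $H=\frac1{\sqrt2}\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$, and for $c\in\mathbb{F}_2^t$ put $H^c=H^{c(1)}\otimes\cdots\otimes H^{c(t)}$. Since $H^2$ is the identity, $H^cH^{c'}=H^{c+c'}$.

Let $\1=(1,\ldots,1)$, and consider the $L\times L$ block matrix whose $(p,q)$ block is
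$$
H^{\1+c_p+c_q}=H^{\1+c_p}H^{c_q}.
$$
This factorization shows that its rank is $2^t$. Its diagonal blocks equal $H^{\otimes t}$, so it has the form $I_L\otimes H^{\otimes t}+R_0$, where $R_0$ consists of the off-diagonal blocks. Each of these is an orthogonal matrix with at most $2^{3t/4}$ nonzero entries in each row. Hence $\|R_0\|\le L$, and the rows of $R_0$ have at most $Lm^{3/4}$ nonzero entries. Multiply on the right by the orthogonal matrix $U=H^{\otimes s}\otimes I_{2^t}$, whose rows have $L$ nonzero entries. The matrices $W=H^{\otimes(s+t)}$ and $R=R_0U$ are as required.
\end{proof}

\begin{lem}\label{lem:type}
If $m\le2N$ and $L$ are as in Lemma~\ref{lem:walsh}, and $\nu=\lfloor L^2m^{3/4}\rfloor$, then
\begin{equation}\label{eq:recursion}
\tau(m)\lesssim\Lambda^{14}\left(\tau(2m/L)+L^2\tau(\nu)\right).
\end{equation}
\end{lem}

\begin{proof}
Let $\chi_i$ and $r_i$ be the rows of $W$ and $R$. The vectors $\chi_i+r_i$ span a subspace $I$ of dimension at most $k=m/L$. Fix $T:\ell_2^m\to X$ and put $M^2=\frac1m\sum_j\|Te_j\|^2$. Note that $\|T\|\le\sqrt mM$, so that $\eta\le M$.

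We define $k$-dimensional subspaces $F_A\subseteq\R^A$, starting with $F_B=\R^B$ at the leaves. If $A$ has children $B,B'$, take the greedy basis for the restriction of $T$ to $F_B\oplus F_{B'}$. Let $F_A$ be the span of its first $k$ vectors, and $H_A$ the span of the remaining $k$. By Lemma~\ref{lem:cotype} and~\eqref{eq:TJ},
$$
\|T|_{H_A}\|^2\lesssim\frac{\Lambda^{20}}k\ell(T|_{F_B\oplus F_{B'}})^2\lesssim\frac{\Lambda^{20}\tau(2k)^2}k\sum_{j\in A}\|Te_j\|^2.
$$
The intervals at each depth partition $[m]$, so
\begin{equation}\label{eq:merge}
\sum_{A\in\cD\setminus\cL}\|T|_{H_A}\|^2\lesssim\Lambda^{20}\tau(2k)^2sLM^2.
\end{equation}
By construction, $\R^m$ is the orthogonal sum of $F_{[m]}$ and the spaces $H_A$.

Apply Lemma~\ref{lem:linear} with $E_{[m]}=I+F_{[m]}+H_{[m]}$, and with $E_A=H_A$ for the other $A\in\cD\setminus\cL$. Let $P$ be the orthogonal projection onto $F_{[m]}$. By~\eqref{eq:u upper} and~\eqref{eq:merge}, the operator $u-uP$ has norm $O(\Lambda^{12}\tau(2k)\sqrt LM)$. So~\eqref{eq:rank} gives
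$$
\frac1m\sum_i\|(u-uP)\chi_i\|\lesssim\Lambda^{14}\tau(2k)M.
$$
By~\eqref{eq:u upper}, \eqref{eq:cotype} and~\eqref{eq:TJ},
$$
\frac1m\sum_i\|uP\chi_i\|\le D\Big(\frac1m\sum_i\|TP\chi_i\|^2\Big)^{1/2}+\eta\lesssim\frac{\Lambda^{12}\ell(TP)}{\sqrt m}+M\lesssim\Lambda^{12}\tau(k)M.
$$
Substituting in~\eqref{eq:u lower}, we conclude that for every $T$,
\begin{equation}\label{eq:deterministic}
\frac1m\sum_i\|T\chi_i\|\lesssim\Lambda^{14}\tau(2k)M+\frac\Lambda m\sum_i\sum_{B\in\cL}\|TP_Br_i\|.
\end{equation}

Now let $z_1,\ldots,z_m\in X$ satisfy $\sum_j\|z_j\|^2=m$. Apply~\eqref{eq:deterministic} to the random operator $Te_j=g_jz_j$, where the $g_j$ are independent standard Gaussian variables, and take expectations. We have $\E M\le1$, and each $T\chi_i$ has the law of $m^{-1/2}\sum_jg_jz_j$. Since $r_i$ has at most $\nu$ nonzero entries,
$$
\E\|TP_Br_i\|^2\le\tau(\nu)^2\sum_{j\in B}R_{ij}^2\|z_j\|^2.
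$$
The columns of $R$ have length at most $L$, so by the Cauchy-Schwarz inequality
$$
\E\,\frac1m\sum_i\sum_{B\in\cL}\|TP_Br_i\|\le\sqrt L\,\tau(\nu)\Big(\frac1m\sum_{i,j}R_{ij}^2\|z_j\|^2\Big)^{1/2}\le L^{3/2}\tau(\nu).
$$
Thus $m^{-1/2}\E\|\sum_jg_jz_j\|\lesssim\Lambda^{14}\tau(2k)+\Lambda L^{3/2}\tau(\nu)$, which implies~\eqref{eq:recursion}.
\end{proof}

It remains to iterate~\eqref{eq:recursion}. Write $\tau_a=\tau(2^a)$. There is $b\ge1$ with $b\lesssim\log\Lambda$ such that
$$
\tau_a\le2^b\left(\tau_{a-s+1}+2^{2s}\tau_{\lfloor0.9a\rfloor}\right)\qquad(2^a\le2N,\ 1\le s\le a/20).
$$
We prove by induction on $a$ that $\tau_a\le2^x$, where $x=100\sqrt{ab}$. If $x\ge a/2$ this follows from $\tau(j)\le\sqrt j$. Otherwise $x>2\cdot10^4b$, and $s=\lceil x/100\rceil$ satisfies $\sqrt{ab}/2\le s-1$ and $s\le a/20$. By the inductive hypothesis, the base $2$ logarithms of the two terms on the right are at most
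$$
b+x-50(s-1)\sqrt{b/a}\le x-24b\qquad\text{and}\qquad b+2s+0.95x\le b+2+0.97x.
$$
Both are at most $x-1$, which completes the induction. Taking $a=\lceil\log_2N\rceil$, we get for every $E\subseteq X$ of dimension at most $N$,
$$
c_2(E)\le T_2(E)C_2(E)\lesssim\Lambda^{11}\exp\left(O\big(\sqrt{\log N\log\Lambda}\big)\right).
$$
Since $\Lambda\le N$, this proves~\eqref{eq:main}.\qed

\begin{proof}[Proof of Corollary~\ref{cor:type}]
By the Maurey-Pisier theorem~\cite{MP76}, $X$ contains $2$-isomorphic copies of $\ell_p^N$ for all $N$, for some $p$ with $|1/p-1/2|\ge\e/6$. Hence $\Delta_X(N)\ge\frac12N^{\e/6}$. Put $\gamma=c\e^2$. If the conclusion fails, then for all large $N$ the hypothesis of Theorem~\ref{thm:upper} holds with $K=D=N^{2\gamma}$. (The finitely many exceptional values of $n$ are handled by the linear span of the subset.) So $\Delta_X(N)\le N^{C\sqrt{5\gamma}}$ for large $N$, which is a contradiction if $c$ is small enough.
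\end{proof}

\section{Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

Let $S$ be a set with at most $n$ points, where $n\ge3$. Orient each pair of distinct points of $S$, and for a function $f$ on $S$ and a pair $e=(x,y)$ write $\nabla f(e)=f(x)-f(y)$. Given positive weights $c_e$, let $\|\cdot\|_c$ and $\langle\cdot,\cdot\rangle_c$ be the norm and scalar product of the weighted $L_2$ space on the pairs. Let $\Pi$ be the orthogonal projection whose kernel is the space of gradients $\nabla f$. It acts coordinatewise on functions with values in a Euclidean space.

The localization theorem~\cite[Theorem 1.5]{SRS18} states that, for any weights, the entrywise absolute value of the matrix of the orthogonal projection onto the gradients has operator norm $O(\log^2n)$. The same is then true of the entrywise absolute value $|\Pi|$ of $\Pi$. So we can fix $Q\ge4$, depending only on $n$ and of order $(\log n)^4$, such that $|\Pi|$ has norm at most $\frac12\sqrt Q$. For a nonnegative function $\delta$ on the pairs put $\delta^*=\sum_{j\ge0}(Q^{-1/2}|\Pi|)^j\delta$, as in Rubio de Francia's iteration. Then
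$$
\delta\le\delta^*,\qquad\|\delta^*\|_c\le2\|\delta\|_c,\qquad|\Pi|\delta^*\le\sqrt Q\,\delta^*.
$$
The following commutator estimate says that a gradient remains close to a gradient when it is multiplied by a slowly varying function of its size.

\begin{lem}\label{lem:commutator}
Let $v$ be a real valued gradient with $|v|\le\delta^*$. For $l\ge0$ let $v_l$ be the restriction of $v$ to the pairs on which $Q^{-l-1}\delta^*<|v|\le Q^{-l}\delta^*$. Then for all real numbers $\psi_0,\psi_1,\ldots$,
$$
\Big\|\Pi\sum_l\psi_lv_l\Big\|_c^2\le\sum_l(\psi_{l+1}-\psi_l)^2\|v_l\|_c\|v_{l+1}\|_c+\sum_l\|v_l\|_c^2\sum_{j\ge2}(\psi_{l+j}-\psi_l)^2Q^{\frac32-j}.
$$
\end{lem}

\begin{proof}
The matrix $\gamma_{lm}=\langle\Pi v_l,v_m\rangle_c$ is symmetric and has finitely many nonzero entries. Its rows sum to zero because $\Pi v=0$. So the left side equals $-\sum_{l<m}(\psi_m-\psi_l)^2\gamma_{lm}$. Now use $|\gamma_{l,l+1}|\le\|v_l\|_c\|v_{l+1}\|_c$ and
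$$
|\gamma_{l,l+j}|\le Q^{-l-j}\langle|v_l|,|\Pi|\delta^*\rangle_c\le Q^{\frac12-l-j}\langle|v_l|,\delta^*\rangle_c\le Q^{\frac32-j}\|v_l\|_c^2.\qedhere
$$
\end{proof}

\noindent\emph{Proof of part (a).} Put $s_j=2^{2^j}$, $d_j=s_j^{30}$ and $H_j=\ell_2^{d_j}$. For integers $g\ge g_0$, where $g_0$ is a large constant, let $J_g=\{2^g,\ldots,2^{g+1}-1\}$ and $M_g=(d_{2^{g+1}})^{10}$. For $j\in J_g$ choose unit vectors $\varphi_{j,1},\ldots,\varphi_{j,M_g}\in H_j$ such that
\begin{equation}\label{eq:frames}
|\langle\varphi_{j,t},\varphi_{j,t'}\rangle|\le s_j^{-10}\quad(t\ne t'),\qquad\sum_{\substack{j,l\in J_g\\j\ne l}}\Big\|\frac1{M_g}\sum_t\varphi_{j,t}\otimes\varphi_{l,t}\Big\|_{S_1}\le1,
\end{equation}
where $S_1$ is the trace norm. Vectors with independent entries $\pm d_j^{-1/2}$ will do. Indeed, the first condition fails for a given $j$ with probability at most $2M_g^2\exp(-s_j^{10}/2)$, and the sum in the second has expectation at most $4^g(d_{2^{g+1}}/M_g)^{1/2}$.

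Any set of at most $s_j^{10}$ of the vectors $\varphi_{j,t}$ has a Gram matrix of norm at most $2$. Hence, if $j<l$ belong to $J_g$ and $0\ne x\in H_l$, then the set $\mathcal T_j(x)=\{t:\ |\langle x,\varphi_{l,t}\rangle|\ge s_j^{-3}|x|\}$ satisfies
\begin{equation}\label{eq:bessel}
|\mathcal T_j(x)|\le2s_j^6,\qquad\sum_{t\in\mathcal T_j(x)}\langle x,\varphi_{l,t}\rangle^2\le2|x|^2.
\end{equation}
Let $\theta_j(\lambda)=\max\{0,1+\log\lambda/\log s_j\}$ for $0\le\lambda\le1$, and define $F_{jl}:H_l\to H_j$ by $F_{jl}(0)=0$ and
$$
F_{jl}(x)=\sum_t\theta_j\left(\frac{|\langle x,\varphi_{l,t}\rangle|}{|x|}\right)\langle x,\varphi_{l,t}\rangle\varphi_{j,t}.
$$
This mapping is odd and homogeneous, $|F_{jl}(x)|\le2|x|$, and $F_{jl}(\varphi_{l,t})=\varphi_{j,t}$. Let $H$ be the algebraic direct sum of the spaces $H_j$, $j\ge2^{g_0}$, with its Euclidean norm. Define $\Omega:H\to H$ by
$$
\Omega(x)_j=\sum_{l\in J_g,\ l>j}\frac{F_{jl}(x_l)}{l-j}\qquad(j\in J_g).
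$$
The coefficients $1/(l-j)$ are chosen because this triangular matrix is unbounded, while its off-diagonal corners are bounded by Hilbert's inequality.

Given $n\ge3$, let $j_0$ be the least $j\ge2^{g_0}$ with $d_j>\log n$. Write $x=x^-+x^+$ for the decomposition of $x\in H$ into its parts with $j<j_0$ and $j\ge j_0$.

\begin{lem}\label{lem:trivial}
If $S\subseteq H$ has at most $n$ points, there is $f:S\to H$ with $f=f^+$ such that
$$
|f(x)-f(y)-\Omega(x-y)^+|\lesssim|x-y|\qquad(x,y\in S).
$$
\end{lem}

\begin{proof}
Fix positive weights on the pairs, and let $\nabla x_l$ be the gradient of the mapping $x\mapsto x_l$. We claim that for $j<l$ in the same $J_g$,
\begin{equation}\label{eq:claim}
\|\Pi F_{jl}(\nabla x_l)\|_c\lesssim\e\|\nabla x_l\|_c,\qquad\text{where }\e=\frac{\log Q}{\log s_j}.
\end{equation}
Write $s=s_j$. We may assume that $Q\le s$, since otherwise~\eqref{eq:claim} follows from $|F_{jl}(x)|\le2|x|$. Put $\delta=|\nabla x_l|$ and $v^t=\langle\nabla x_l,\varphi_{l,t}\rangle$. With the notation of Lemma~\ref{lem:commutator}, let $h^t=\sum_i\theta_j(Q^{-i})v_i^t$.

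Consider a pair on which $\delta>0$. There, both $h^t$ and the coefficient of $\varphi_{j,t}$ in $F_{jl}(\nabla x_l)$ vanish unless $t\in\mathcal T_j(\nabla x_l)$. They differ by at most $|v^t|(\log Q+\log(\delta^*/\delta))/\log s$. So by~\eqref{eq:bessel}, on every pair,
\begin{equation}\label{eq:step}
\Big|F_{jl}(\nabla x_l)-\sum_th^t\varphi_{j,t}\Big|\lesssim\e\delta^*,\qquad\sum_t|h^t|\le2s^3\delta.
\end{equation}
Consecutive terms of the sequence $\theta_j(Q^{-i})$ differ by at most $\e$, and the terms with $Q^i\ge s$ vanish. If $Q^{i-1}<s$, then $|v^t|\ge s^{-3}\delta$ on the support of $v_i^t$. Lemma~\ref{lem:commutator} and~\eqref{eq:bessel} therefore give
$$
\sum_t\|\Pi h^t\|_c^2\lesssim\e^2\sum_t\sum_{i:\ Q^{i-1}<s}\|v_i^t\|_c^2\le2\e^2\|\delta\|_c^2.
$$
By~\eqref{eq:frames} and the second bound in~\eqref{eq:step},
$$
\Big\|\sum_t(\Pi h^t)\varphi_{j,t}\Big\|_c^2\le\sum_t\|\Pi h^t\|_c^2+s^{-10}\Big\||\Pi|\sum_t|h^t|\Big\|_c^2\lesssim(\e^2+s^{-4}Q)\|\delta\|_c^2\lesssim\e^2\|\delta\|_c^2.
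$$
Combined with the first bound in~\eqref{eq:step}, this proves~\eqref{eq:claim}.

For $j\ge j_0$ we have $\log Q/\log s_j\lesssim2^{j_0-j}$. So~\eqref{eq:claim} and the Cauchy-Schwarz inequality yield
$$
\|\Pi\,\Omega(\nabla x)^+\|_c^2\lesssim\sum_{j\ge j_0}4^{j_0-j}\sum_l\|\nabla x_l\|_c^2\lesssim\|\nabla x\|_c^2.
$$
Thus for every choice of weights there is $f$ with $\|\nabla f-\Omega(\nabla x)^+\|_c^2\lesssim\|\nabla x\|_c^2$. The left side is convex in $f$ and both sides are linear in the weights, so the minimax theorem provides one $f$ that works for all pairs.
\end{proof}

When $n=3$ we have $x^+=x$ for all $x\in H$. Applying Lemma~\ref{lem:trivial} to $\{0,x,x+y\}$, we get $|\Omega(x+y)-\Omega(x)-\Omega(y)|\lesssim|x|+|y|$. Therefore
$$
\|(y,x)\|=|y-\Omega(x)|+|x|
$$
is a quasi-norm on $H\oplus H$, and the completion $Z$ is a twisted sum of two Hilbert spaces~\cite{KP79}. By a theorem of Kalton~\cite{Kal78}, the quasi-norm of such a twisted sum is equivalent to a norm. We keep working with the quasi-norm.

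Let $S\subseteq Z$ have $n\ge3$ points. After a small perturbation, $S\subseteq H\oplus H$. We have $\Omega(x)^+=\Omega(x^+)^+$ and $\Omega(x)^-=\Omega(x^-)+\Omega(x^+)^-$. By Hilbert's inequality,
$$
|\Omega(x^+)^-|^2\le4\sum_{j<j_0}\Big(\sum_{l\ge j_0}\frac{|x_l|}{l-j}\Big)^2\le4\pi^2|x^+|^2.
$$
Hence, with constants that do not depend on $n$,
\begin{equation}\label{eq:split}
\|(y,x)\|\asymp\|(y^-,x^-)\|+|y^+-\Omega(x^+)^+|+|x^+|.
\end{equation}
Take $f$ from Lemma~\ref{lem:trivial} for the set $\{x^+:\ (y,x)\in S\}$. Distances between the points $(y^+-f(x^+),x^+)$ in Hilbert space are comparable to the sum of the last two terms of~\eqref{eq:split}, evaluated on differences. By the J-L lemma these points can be replaced by points $\Psi(y,x)$ in a subspace of $\bigoplus_{j\ge j_0}H_j$ of dimension $O(\log n)$. By~\eqref{eq:split}, the mapping $(y,x)\mapsto(y^-+\Psi(y,x),x^-)$ embeds $S$ into $Z$ with distortion $O(1)$. Its image spans a subspace of dimension $2\sum_{j<j_0}d_j+O(\log n)=O(\log n)$.

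It remains to bound $\Delta_Z$ from below. Let $E_g\subseteq Z$ consist of the pairs $(y,x)$ supported on $J_g$, and put $\Delta=c_2(E_g)$. Take a Euclidean norm on $E_g$ that realizes this distance, and for each $x$ let $Bx$ be the vector $y$ that minimizes the Euclidean norm of $(y,x)$. Then $B$ is linear, and comparison with $(\Omega(x),x)$ shows that $|Bx-\Omega(x)|\lesssim\Delta|x|$. Since $|\Omega(x)|\lesssim|x|$ when $x$ lies in a single $H_l$, all the blocks $B_{jl}:H_l\to H_j$ have norm $O(\Delta)$. For the unit vectors $x^t=2^{-g/2}\sum_{l\in J_g}\varphi_{l,t}$, the second part of~\eqref{eq:frames} gives $\frac1{M_g}\sum_t\langle Bx^t,x^t\rangle\lesssim\Delta$. On the other hand,
$$
\langle\Omega(x^t),x^t\rangle=2^{-g}\sum_{\substack{j,l\in J_g\\j<l}}\frac1{l-j}\gtrsim g.
$$
So $c_2(E_g)\gtrsim g$. Since $\log\log\log(\dim E_g)\lesssim g$, part (a) follows.\qed

\medskip

\noindent\emph{Proof of part (b).} Implied constants may now depend on $a$. Recall~\eqref{eq:Phi}. Since $a\beta_i\le\frac12$, differentiation gives $\Phi_i''\ge0$ and
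\begin{equation}\label{eq:derivative}
tw_i(t)\le\Phi_i'(t)\le2tw_i(t).
\end{equation}
A finitely supported unit vector $z$ satisfies $\sum_i\Phi_i(|z_i|)=1$, and in particular $|z|\le1$. All the vectors $\sum_{i\le N}\pm e_i$ have the same norm $\lambda\ge\sqrt N$, and $\lambda^2=\sum_{i\le N}w_i(1/\lambda)\ge Nw_N(N^{-1/2})$. By the parallelogram identity,
$$
\Delta_{X_a}(N)\ge\lambda/\sqrt N\gtrsim(\log N/\log\log N)^{a/2}.
$$

Let $S\subseteq X_a$ have $n$ points. We may assume that $n$ is large and that the points are finitely supported. Put $k=\log n$, $J=\lceil100a\rceil$ and $t_1=Q^{-2J}$. Let $\delta(e)$ be the distance between the two points of a pair $e$. Call the pair \emph{flat} if its normalized difference $z$ satisfies $\sum_{|z_i|\le t_1}\Phi_i(|z_i|)\ge\frac12$. We construct two Lipschitz mappings, one that separates the flat pairs and one that separates the others.

\smallskip

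The first is a mapping $f$ into Hilbert space with $|\nabla f|\lesssim\delta$ on all pairs and $|\nabla f|\gtrsim\delta$ on flat pairs. Squared Euclidean distances form a convex cone. So by the usual separation argument (see~\cite{LLR95}) it suffices to prove the following. Given nonnegative weights $\alpha,\alpha'$ with $\sum\alpha\delta^2=\sum\alpha'\delta^2=1$ and with $\alpha$ supported on flat pairs, there is $f$ such that
\begin{equation}\label{eq:average}
\sum\alpha'|\nabla f|^2\le12\qquad\text{and}\qquad\sum\alpha|\nabla f|^2\ge\frac1{16}.
\end{equation}
Choose positive weights $c\ge\alpha+\alpha'$ with $\|\delta\|_c^2\le3$. Let $v^i$ be the gradient of the $i$th coordinate, and put
$$
\omega_{i,l}=w_i(Q^{-l})^{1/2},\qquad\psi_{i,l}=\omega_{i,l}\min\Big\{1,\max\Big\{0,\frac lJ-1\Big\}\Big\},\qquad h^i=\sum_l\psi_{i,l}v_l^i.
$$
Since $w_i$ is decreasing and $\delta\le\delta^*$,
\begin{equation}\label{eq:energy}
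\sum_{i,l}\omega_{i,l}^2\|v_l^i\|_c^2\le\sum_ec_e\delta^*(e)^2\sum_i\Phi_i\left(\frac{|v^i(e)|}{\delta^*(e)}\right)\le\|\delta^*\|_c^2\le12.
\end{equation}
In particular $h=(h^i)_i$ satisfies $\|h\|_c^2\le12$. For $l\ge J$ we have $1\le\omega_{i,l+1}/\omega_{i,l}\le1+a/J$. So for all $l\ge0$ and $j\ge2$,
$$
|\psi_{i,l+1}-\psi_{i,l}|\le\frac{2a}J\omega_{i,l},\qquad(\psi_{i,l+j}-\psi_{i,l})^2\le\omega_{i,l+j}^2\le(1+j\log Q)^a\omega_{i,l}^2.
$$
By Lemma~\ref{lem:commutator} and~\eqref{eq:energy}, for large $n$,
$$
\|\Pi h\|_c^2\le12\Big(\frac{4a^2}{J^2}+\sum_{j\ge2}(1+j\log Q)^aQ^{\frac32-j}\Big)\le\frac1{16}.
$$
Suppose that $0<|v^i|\le t_1\delta$ on some pair. Then this pair is in the support of $v_l^i$ for some $l\ge2J$, and $\psi_{i,l}^2=\omega_{i,l}^2\ge\frac12\omega_{i,l+1}^2\ge\frac12w_i(|v^i|/\delta)$. It follows that $|h|^2\ge\delta^2/4$ on flat pairs. Hence the mapping $f$ defined by $\nabla f=h-\Pi h$ satisfies~\eqref{eq:average}. Having obtained one mapping that works for all pairs, we use the J-L lemma to make it take values in $\ell_2^{O(k)}$.

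\smallskip

The second mapping is linear. Put $t_0=k^{-1/8}$, $N_0=\lfloor\exp(k^{1/4})\rfloor$ and $G_i=w_i(t_0)^{1/2}$, and let $|x|_G^2=\sum_iG_i^2x_i^2$. Then
$$
G_i\lesssim1\ \text{ for }i>N_0,\qquad G:=\max_iG_i\lesssim(\log k)^{a/2},\qquad w_i(t_1)\lesssim G_i^2\ \text{ for all }i.
$$
Let $V$ be the set of vectors in the unit ball of $X_a$ that are supported on at most $k^{1/4}$ of the first $N_0$ coordinates. Note that $|v|_G\le G$ for $v\in V$. Each normalized difference $z$ of points of $S$ can be written as $z=v_z+y_z$ with $v_z\in V$ and $|y_z|_G\lesssim1$: let $v_z$ consist of the coordinates $i\le N_0$ with $|z_i|\ge t_0$.

Put $q=\lceil G^2\rceil$. Consider the subspaces spanned by one of the vectors $z$ or $y_z$ together with at most $qk^{1/4}$ of $e_1,\ldots,e_{N_0}$. There are $e^{O(k)}$ such subspaces, each of dimension at most $k$. Applying the linear J-L lemma to nets of their spheres, we obtain a linear mapping $u$ into $\ell_2^d$, with $d=O(k)$, such that $\frac12|x|_G\le|ux|\le2|x|_G$ on each of them. Let $Y$ be $\R^d$ with the norm whose unit ball is the convex hull of $uV$ and the Euclidean unit ball. Then $\|uz\|_Y\le1+2|y_z|_G\lesssim1$, so $u:S\to Y$ is $O(1)$-Lipschitz.

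Let $z$ be the normalized difference of a pair that is not flat, and put $\lambda=\|uz\|_Y>0$. There is $v\in\conv V$ with $|uz/\lambda-uv|\le1$. Write $v$ as the mean of a random element of $V$ and average $q$ independent copies, as in Maurey's empirical method~\cite{Pis81}. This gives an average $v'$ of $q$ elements of $V$ with $|u(v-v')|\le2G/\sqrt q\le2$. Therefore
$$
|z/\lambda-v'|_G\le2|u(z/\lambda-v')|\le6.
$$
Define $\phi_i=z_iw_i(|z_i|)$ if $|z_i|>t_1$, and $\phi_i=0$ otherwise. Since the pair is not flat, $\langle\phi,z\rangle\ge\frac12$. Since $w_i(t_1)\lesssim G_i^2$, we have $\sum_i\phi_i^2/G_i^2\lesssim\sum_i\Phi_i(|z_i|)=1$. Finally, by convexity and~\eqref{eq:derivative},
$$
|\phi_iv_i'|\le\Phi_i'(|z_i|)|v_i'|\le\Phi_i(|v_i'|)+\Phi_i(|z_i|),
$$
so that $\langle\phi,v'\rangle\le2$. Hence
$$
\frac1{2\lambda}\le\langle\phi,v'\rangle+\langle\phi,z/\lambda-v'\rangle\lesssim1,
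$$
that is, $\|uz\|_Y\gtrsim1$. Thus $x\mapsto(f(x),ux)$ embeds $S$ with distortion $O(1)$ into $\ell_2^{O(k)}\oplus Y$, a space of dimension $O(\log n)$. This completes the proof of Theorem~\ref{thm:lower}.\qed

\section{Remarks and open problems}\label{sec:open}

The results above leave several questions unanswered.

\begin{enumerate}
\item The bounds of Theorems~\ref{thm:upper} and~\ref{thm:lower} do not match. Does the metric J-L lemma imply that $\Delta_X(N)\le(\log N)^{C(K,D)}$? By Theorem~\ref{thm:lower}(b), the exponent could not be a universal constant. Theorem~\ref{thm:upper} gives such a bound for the cotype $2$ constants, so the question concerns only type. The square root in~\eqref{eq:main} comes from balancing the two terms of~\eqref{eq:recursion}: the first is useful only when $L$ is large, and the second loses a power of $L$.

\item The gap is wider when the targets are required to be subspaces of $X$, since we do not know how to use this requirement in the proof of Theorem~\ref{thm:upper}. Is this version of the metric J-L lemma equivalent to $X$ being a weak Hilbert space in the sense of~\cite{Pis89}? We have not proved either implication.

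\item It is observed in~\cite{JN10} that the linear J-L lemma implies superreflexivity, by a theorem of Pisier that requires $\Delta_X(N)=o(\log N)$. The spaces $X_a$ with $a>2$ show that this argument is not available for the metric J-L lemma. We do not know whether the conclusion remains true.

\item For $\ell_p$, Corollary~\ref{cor:type} gives the exponent $1+c(1/p-1/2)^2$, which we have not tried to optimize. When $p>2$ and the target is $\ell_p^d$, the lower bound of~\cite{NR26} is larger. Corollary~\ref{cor:type} has the advantage that it applies to every target norm, and to every space in which some $\ell_p$ with $p\ne2$ is finitely representable.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{AW17} J.~Alman and R.~Williams. Probabilistic rank and matrix rigidity. In {\em STOC 2017}, pages 641--652. ACM, 2017.

\bibitem{Bou87} J.~Bourgain. Remarks on the extension of Lipschitz maps defined on discrete sets and uniform homeomorphisms. In {\em Geometrical aspects of functional analysis (1985/86)}, Lecture Notes in Math. 1267, pages 157--167. Springer, 1987.

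\bibitem{BC05} B.~Brinkman and M.~Charikar. On the impossibility of dimension reduction in $\ell_1$. {\em J. ACM}, 52(5):766--788, 2005.

\bibitem{CS02} M.~Charikar and A.~Sahai. Dimension reduction in the $\ell_1$ norm. In {\em FOCS 2002}. IEEE, 2002.

\bibitem{GNS12} O.~Giladi, A.~Naor, and G.~Schechtman. Bourgain's discretization theorem. {\em Ann. Fac. Sci. Toulouse Math. (6)}, 21(4):817--837, 2012.

\bibitem{JL84} W.~B. Johnson and J.~Lindenstrauss. Extensions of Lipschitz mappings into a Hilbert space. {\em Contemp. Math.}, 26:189--206, 1984.

\bibitem{JN10} W.~B. Johnson and A.~Naor. The Johnson-Lindenstrauss lemma almost characterizes Hilbert space, but not quite. {\em Discrete Comput. Geom.}, 43(3):542--553, 2010. arXiv:0807.1919.

\bibitem{Kal78} N.~J. Kalton. The three space problem for locally bounded $F$-spaces. {\em Compositio Math.}, 37(3):243--276, 1978.

\bibitem{KP79} N.~J. Kalton and N.~T. Peck. Twisted sums of sequence spaces and the three space problem. {\em Trans. Amer. Math. Soc.}, 255:1--30, 1979.

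\bibitem{Kw72} S.~Kwapie\'n. Isomorphic characterizations of inner product spaces by orthogonal series with vector valued coefficients. {\em Studia Math.}, 44:583--595, 1972.

\bibitem{LMN05} J.~R. Lee, M.~Mendel, and A.~Naor. Metric structures in $L_1$: dimension, snowflakes, and average distortion. {\em European J. Combin.}, 26(8):1180--1190, 2005.

\bibitem{LN04} J.~R. Lee and A.~Naor. Embedding the diamond graph in $L_p$ and dimension reduction in $L_1$. {\em Geom. Funct. Anal.}, 14(4):745--747, 2004.

\bibitem{LLR95} N.~Linial, E.~London, and Y.~Rabinovich. The geometry of graphs and some of its algorithmic applications. {\em Combinatorica}, 15(2):215--245, 1995.

\bibitem{Mal22} Y.~Malykhin. Matrix and tensor rigidity and $L_p$-approximation. {\em J. Complexity}, 72, 2022. arXiv:2010.14801.

\bibitem{Mat96} J.~Matou\v{s}ek. On the distortion required for embedding finite metric spaces into normed spaces. {\em Israel J. Math.}, 93:333--344, 1996.

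\bibitem{MP76} B.~Maurey and G.~Pisier. S\'eries de variables al\'eatoires vectorielles ind\'ependantes et propri\'et\'es g\'eom\'etriques des espaces de Banach. {\em Studia Math.}, 58:45--90, 1976.

\bibitem{MP86} V.~D. Milman and G.~Pisier. Banach spaces with a weak cotype 2 property. {\em Israel J. Math.}, 54(2):139--158, 1986.

\bibitem{Naor18} A.~Naor. Metric dimension reduction: a snapshot of the Ribe program. In {\em Proceedings of the ICM 2018}, Vol.~I. arXiv:1809.02376.

\bibitem{NPS20} A.~Naor, G.~Pisier, and G.~Schechtman. Impossibility of dimension reduction in the nuclear norm. {\em Discrete Comput. Geom.}, 63(2):319--345, 2020.

\bibitem{NR26} A.~Naor and K.~Ren. A threshold phenomenon for embeddings of Euclidean snowflakes and impossibility of dimension reduction. Preprint, 2026. arXiv:2609.01079.

\bibitem{OAI26} OpenAI. Subpolynomial dimension reduction in $L_p$. Preprint, September 2026. \texttt{github.com/openai/math}.

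\bibitem{Pis81} G.~Pisier. Remarques sur un r\'esultat non publi\'e de B.~Maurey. In {\em S\'eminaire d'Analyse Fonctionnelle 1980--1981}, Exp.~V. \'Ecole Polytechnique, 1981.

\bibitem{Pis89} G.~Pisier. {\em The volume of convex bodies and Banach space geometry}. Cambridge University Press, 1989.

\bibitem{SRS18} A.~Schild, S.~Rao, and N.~Srivastava. Localization of electrical flows. In {\em SODA 2018}. SIAM, 2018. Theorem numbering as in arXiv:1708.01632.

\bibitem{TJ79} N.~Tomczak-Jaegermann. Computing $2$-summing norm with few vectors. {\em Ark. Mat.}, 17(2):273--277, 1979.

\end{thebibliography}

\end{document}
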